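\documentclass[a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Null controllability of the Stokes system\\ in two-dimensional Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Stokes equations with the no-slip condition in an arbitrary bounded Lipschitz domain of the plane. We prove that the system can be driven to rest in any time by a force acting on any set of positive measure, and that the same holds for the Navier--Stokes equations with small data. The proof goes through a spectral inequality with constant $\exp(C\sqrt\lambda\,\ln^3\lambda)$, which is optimal up to the logarithm. We first show that Stokes waves are observed from a sawtooth region which touches only a well chosen part of the boundary. We then propagate smallness to this region with an iterated Carleman inequality of Bukhgeim's type, whose weight is the one used by Boulakia, Egloffe and Grandmont for an inverse Robin problem.
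\end{abstract}

\noindent\textit{Keywords:} Stokes system, Navier--Stokes system, Null controllability, Lipschitz domain, Carleman inequality, Spectral inequality.

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded connected open set whose boundary is locally the graph of a Lipschitz function. The Lipschitz constant is arbitrary, and $\Omega$ may have holes. Let $\omega\subset\Omega$ be a measurable set of positive measure and let $T>0$. We consider the controlled system
\begin{equation}\label{stokes}
\left\{\begin{array}{rcll}
\partial_t u-\Delta u+\nabla p&=&h\,\mathbf 1_\omega,&\text{in }(0,T)\times\Omega,\\
\dv u&=&0,&\text{in }(0,T)\times\Omega,\\
u&=&0,&\text{on }(0,T)\times\partial\Omega,\\
u(0)&=&u_0,&\text{in }\Omega.
\end{array}\right.
\end{equation}
The problem is to find, for each $u_0$, a square integrable force $h$ such that $u(T)=0$. This linear question is the starting point for the control of viscous flows, and the walls that bound such flows are often not smooth.

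Approximate controllability from an open set needs no regularity of the boundary, since it follows from the unique continuation theorem of C.~Fabre and G.~Lebeau \cite{FL}. Null controllability is a quantitative property, and it does involve the boundary. In smooth domains it was proved with global Carleman inequalities by O.~Yu.~Imanuvilov \cite{Ima} and by E.~Fern\'andez-Cara, S.~Guerrero, O.~Yu.~Imanuvilov and J.-P.~Puel \cite{FGIP}. Still in smooth domains, F.~W.~Chaves-Silva and G.~Lebeau \cite{CL} established a spectral inequality with constant $\exp(C\sqrt\lambda)$, and measurable control sets were treated in \cite{CSZ}. These works are the closest to ours. Their estimates of the pressure or of the vorticity at the wall use the smoothness of the normal. To our knowledge, no published result covers general Lipschitz domains.

More is available for the heat equation. The spectral method of G.~Lebeau and L.~Robbiano \cite{LR,JL} has been extended to $W^{2,\infty}$ manifolds by N.~Burq and I.~Moyano \cite{BM}, who use a reflection across the boundary. It has been extended to locally star-shaped Lipschitz domains by J.~Apraiz, L.~Escauriaza, G.~Wang and C.~Zhang \cite{AEWZ}, who use a monotonicity formula for harmonic functions. Because of the pressure, neither tool is at hand for system \eqref{stokes}.

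We prove here that \eqref{stokes} is null controllable for all $\Omega$, $\omega$ and $T$ as above (Theorem~\ref{th:control}), and we deduce the local null controllability of the Navier--Stokes equations (Theorem~\ref{th:ns}). Both follow from the inequality
\[
\|f\|_{L^2(\Omega)}\le \exp\big(C\sqrt\lambda\,\ln^3\lambda\big)\,\|f\|_{L^2(\omega)},
\]
valid for sums $f$ of Stokes eigenfunctions with eigenvalues at most $\lambda$ (Theorem~\ref{th:spectral}).

Our starting point is the method of M.~Boulakia, A.-C.~Egloffe and C.~Grandmont \cite{BEG}. To recover a Robin coefficient, they apply a two-dimensional Carleman inequality of A.~L.~Bukhgeim \cite{Buk} to each equation of the cascade $\Delta u=\nabla p$, $\Delta p=0$. Following \cite{CCL}, their weight is $\Psi_1+s\Psi_0$. The function $\Psi_1$ solves a Poisson problem and supplies the positivity. The function $\Psi_0$ is harmonic and, by the Hopf lemma, vanishes linearly at the inaccessible boundary. We use a weight of the same form for the longer cascade formed by the vorticity $w$ and its Laplacians $\Delta w,\Delta^2w,\dots$

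Let us explain why this is not enough by itself. One has to reach points at distance $\lambda^{-1/2}$ from the boundary, at a cost $\exp(\lambda^a)$ with $a<1$. At a corner of angle $\alpha$, the function $\Psi_0$ vanishes to order $\pi/\alpha$. This leads to $a=\pi/(2\alpha)$, which is useless for $\alpha\le\pi/2$, and a Lipschitz boundary may have a dense set of such corners. However, by a theorem of F.~and M.~Riesz, the conclusion of the Hopf lemma holds at almost every boundary point. We therefore propagate smallness only to a union of cones with vertices at good points. We then show, by a multiplier argument without any weight, that a wave cannot stay outside these cones.

Section~\ref{sec:prelim} gathers the tools on the Stokes operator and on Helmholtz systems. Section~\ref{sec:wave} is devoted to the observation of waves. Section~\ref{sec:main} contains the main results: after the Carleman inequality, we treat sums of eigenfunctions, then the evolution problems, and we close with some open questions. A local estimate for analytic functions is proved in the appendix.

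The letters $C$ and $c$ stand for positive constants which may change from line to line. They never depend on $\lambda$ or on the solution. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\Omega)$, and $d(x)=\dist(x,\partial\Omega)$. Data and solutions are real valued.

\section{Preliminary results}\label{sec:prelim}

\subsection{The Stokes operator}

Let $V=\{v\in H^1_0(\Omega)^2:\dv v=0\}$ and let $H$ be the closure of $V$ in $L^2(\Omega)^2$. Elements of $V$ are extended by zero to $\R^2$. We set $\curl v=\partial_1v_2-\partial_2v_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The Stokes operator $A$ is the selfadjoint operator on $H$ associated with the form
\[
(\nabla v,\nabla v')=(\curl v,\curl v'),\qquad v,v'\in V.
\]
It has an orthonormal basis of eigenfunctions $e_j$, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ tending to infinity \cite{Tem}. We denote by $H_\lambda$ the span of the $e_j$ with $\lambda_j\le\lambda$. Testing with $\nabla^\perp C_c^\infty(\Omega)$ shows that the vorticities $w_j=\curl e_j$ satisfy
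\begin{equation}\label{vort}
\Delta w_j=-\lambda_jw_j\quad\text{in }\Omega.
\end{equation}

Each $v\in V$ can be written $v=\nabla^\perp\psi$, with a unique compactly supported $\psi\in H^2(\R^2)$. This stream function is equal to a constant $c_i$ on the $i$-th hole of $\Omega$, and $|c_i|\le C\|v\|$. Fix $\chi_i\in C_c^\infty(\R^2)$ equal to $1$ near the $i$-th hole and to $0$ near the other components of $\R^2\setminus\Omega$. Then $\psi^0=\psi-\sum_i c_i\chi_i$ belongs to $H^2_0(\Omega)$. Hardy's inequalities in Lipschitz domains \cite[Theorem 1.4.4.4]{Gri} give
\begin{equation}\label{hardy}
\|\psi^0/d\|\le C\|v\|,\qquad \|v/d\|+\|\nabla\psi^0/d\|+\|\psi^0/d^2\|\le C\|\nabla v\|.
\end{equation}

\subsection{Estimates near the boundary}

The domain of $A$ need not be contained in $H^2(\Omega)^2$, so we avoid boundary integrals. We push the solution into the domain instead, in the spirit of G.~Savar\'e \cite{Sav}.

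\begin{definition}
A Lipschitz map $Y:\R^2\to\R^2$ is an \emph{inward field} if it is smooth in $\Omega$ with $|\nabla^2Y|\le C/d$, and if there are $c,\eps_0>0$ such that
\begin{equation}\label{inward}
B(x+\eps Y(x),c\eps)\subset\Omega\qquad\text{for all }x\in\overline\Omega,\ 0<\eps\le\eps_0 .
\end{equation}
\end{definition}

There is an inward field $X_0\in C_c^\infty(\R^2)^2$. Indeed, take $X_0=\sum_k\zeta_kn_k$, where $(\zeta_k)$ is a partition of unity near $\partial\Omega$ subordinate to graph charts and $n_k$ is the upward unit vector of the $k$-th chart. In this chart, if a small disc of $\Omega$ is translated by $tn_k$ and its radius is increased by $ct$, it stays in $\Omega$. Applying this to the terms of the sum one after the other gives \eqref{inward}. We fix $X_0$, and we call $c_0$ its constant in \eqref{inward}.

Given an inward field $Y$ and $v=\nabla^\perp\psi\in V$, we set
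\[
\sigma=DY+DY^{T}-(\dv Y)I,\qquad \mathcal Mv=\nabla^\perp(Y\cdot\nabla\psi).
\]
We have $\|\mathcal Mv\|\le C\|\nabla v\|$, and an integration by parts gives
\begin{equation}\label{kinetic}
2(v,\mathcal Mv)=\int_\Omega\sigma\nabla\psi\cdot\nabla\psi .
\end{equation}

\begin{proposition}\label{prop:var}
Let $Y$ be an inward field, $v=\nabla^\perp\psi\in\mathcal D(A)$ and $w=\curl v$. Then
\begin{equation}\label{rellich}
\int_\Omega\big((\dv Y)\,w^2+2w\dv(\sigma\nabla\psi)\big)\le2(Av,\mathcal Mv).
\end{equation}
Moreover, for all $\rho>0$,
\begin{equation}\label{layer}
\int_{\Omega\cap\{d<\rho\}}w^2\le C\rho\,\|\nabla v\|\big(\|\nabla v\|+\|Av\|\big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
For small $\eps>0$, the map $\Phi_\eps=\mathrm{id}+\eps Y$ is a bi-Lipschitz homeomorphism of $\R^2$, and it is smooth in $\Omega$. Set $\psi_\eps=\psi\circ\Phi_\eps^{-1}$ and $v_\eps=\nabla^\perp\psi_\eps$. The field $(\nabla\psi_\eps)\circ\Phi_\eps=D\Phi_\eps^{-T}\nabla\psi$ belongs to $H^1_0(\Omega)^2$, by \eqref{hardy} and the bound on $\nabla^2Y$. Hence $v_\eps\in H^1(\R^2)^2$ is divergence free and vanishes outside $\Phi_\eps(\Omega)$. By \eqref{inward}, $v_\eps\in V$ and $v_\eps=0$ on $\{d<c\eps\}$.

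Let $J_\eps=\det D\Phi_\eps$ and $N_\eps=J_\eps D\Phi_\eps^{-1}D\Phi_\eps^{-T}$. In $\Omega$ we have $(\curl v_\eps)\circ\Phi_\eps=J_\eps^{-1}\dv(N_\eps\nabla\psi)$, and
\[
J_\eps=1+\eps\dv Y+O(\eps^2),\qquad N_\eps=I-\eps\sigma+R_\eps,\qquad |R_\eps|+d\,|\nabla R_\eps|\le C\eps^2 .
\]
Call $Q$ the left-hand side of \eqref{rellich}. A change of variables and \eqref{hardy} give $|Q|\le C\|\nabla v\|^2$ and
\[
\|\curl v_\eps\|^2=\|w\|^2-\eps Q+O(\eps^2\|\nabla v\|^2).
\]
Since $v_\eps-v\in V$, we have $(w,\curl(v_\eps-v))=(Av,v_\eps-v)$. Therefore
\begin{equation}\label{basic}
\|\curl(v_\eps-v)\|^2=-\eps Q-2(Av,v_\eps-v)+O(\eps^2\|\nabla v\|^2).
\end{equation}

Next, $|v_\eps\circ\Phi_\eps-v|\le C\eps|v|$ and $\|v\circ\Phi_\eps-v\|_{L^2(\R^2)}\le C\eps\|\nabla v\|$. Thus $\|v_\eps-v\|\le C\eps\|\nabla v\|$. As $(\psi_\eps-\psi)/\eps$ tends to $-Y\cdot\nabla\psi$ in the sense of distributions, $(v_\eps-v)/\eps$ tends to $-\mathcal Mv$ weakly in $L^2$. The left-hand side of \eqref{basic} is nonnegative, so dividing by $\eps$ and letting $\eps\to0$ gives \eqref{rellich}.

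This left-hand side is also at least the integral of $w^2$ over $\{d<c\eps\}$. With $Y=X_0$, this proves \eqref{layer} for small $\rho$. For the other values of $\rho$ it is trivial.
\end{proof}

\subsection{Interior estimates}

For $\kappa\ge1$, let $\mathcal Z_\kappa$ be the class of smooth maps $Z$ from $\Omega$ to a finite-dimensional Euclidean space such that
\[
\Delta Z=\Lambda Z
\]
for some constant linear map $\Lambda$ of norm at most $\kappa^2$. The class is stable under differentiation. No constant below depends on the dimension of the target space.

\begin{lemma}\label{lem:int}
Let $Z\in\mathcal Z_\kappa$. If $B(x,r)\subset\Omega$ and $r\le1/\kappa$, then, with an absolute constant $C$,
\begin{equation}\label{local}
|Z(x)|\le\frac Cr\|Z\|_{L^2(B(x,r))},\qquad|\nabla Z(x)|\le\frac Cr\sup_{B(x,r)}|Z|.
\end{equation}
Moreover, for every $K\ge1$ there are $C$ and $\gamma\in(0,1)$ with the following property. Let $0<t\le1$ and let $x,x'\in\Omega$ satisfy $d(x),d(x')\ge t/K$ and $|x-x'|\le Kt$. If $|Z|\le M$ on $\Omega\cap\{d\ge t/C\}$, then
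\begin{equation}\label{chain}
|Z(x)|\le Ce^{C\kappa t}M^{1-\gamma}\Big(\sup_{B(x',t/K)}|Z|\Big)^\gamma .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
As in \cite{JL}, we add a variable. The function
\[
\widetilde Z(x,y)=\sum_{k\ge0}\frac{y^{2k}}{(2k)!}(-\Lambda)^kZ(x)
\]
is harmonic in $\Omega\times\R$, equals $Z$ for $y=0$, and satisfies $|\widetilde Z(x,y)|\le e^{\kappa|y|}|Z(x)|$. We apply the classical estimates for harmonic functions to $\widetilde Z\cdot a$, for unit vectors $a$. The mean value property gives \eqref{local}. The three-ball inequality gives, for $B(z,4r)\subset\Omega$ and an absolute $\gamma_0\in(0,1)$,
\[
\sup_{B(z,2r)}|Z|\le Ce^{4\kappa r}\Big(\sup_{B(z,r)}|Z|\Big)^{\gamma_0}\Big(\sup_{B(z,4r)}|Z|\Big)^{1-\gamma_0}.
\]
Since $\Omega$ is a connected Lipschitz domain, $x'$ and $x$ are joined by a path of length at most $Nt$ lying in $\{d\ge t/N\}$, where $N\ge K$ depends only on $K$ and $\Omega$. We apply the last inequality with $r=t/(8N)$ at points of this path spaced by at most $r$. The number of steps is bounded, and \eqref{chain} follows.
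\end{proof}

\section{Observation of waves}\label{sec:wave}

We cut $\partial\Omega$ into finitely many non-overlapping closed arcs $\Gamma_1,\dots,\Gamma_m$, on each of which the oscillation of $X_0$ is at most $c_0/4$.

\begin{definition}
A compact set $F\subset\partial\Omega$ is \emph{admissible} if $F\cap\Gamma_k$ has positive length for each $k$. The associated \emph{sawtooth regions} are
\[
S_K(F)=\{x\in\Omega:\ \dist(x,F)\le K\,d(x)\},\qquad K\ge1.
\]
\end{definition}

An admissible set may have small length and empty interior in $\partial\Omega$. Every compact subset of $\Omega$ lies in $S_K(F)$ for $K$ large.

\subsection{Construction of a multiplier}

\begin{lemma}\label{lem:field}
Let $F$ be admissible. There are $K_1\ge1$ and an inward field $Y$ such that $DY=I$ in $\Omega\setminus S_{K_1}(F)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
Let $y_k,y_k'$ be the endpoints of $\Gamma_k$. For $y\in\Gamma_k$, let $[y_k,y]$ be the corresponding subarc and set
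\[
X^\partial(y)=X_0(y_k)+\frac{\operatorname{length}(F\cap[y_k,y])}{\operatorname{length}(F\cap\Gamma_k)}\big(X_0(y_k')-X_0(y_k)\big).
\]
Nearby points of $\partial\Omega$ are joined by an arc of length comparable to their distance. So $X^\partial$ is Lipschitz on $\partial\Omega$. It is constant on every arc which avoids $F$, and $|X^\partial-X_0|\le c_0/4$.

Let $X^W$ be the Whitney extension of $X^\partial$ \cite[Chapter VI, \S2]{Ste}. It is Lipschitz on $\R^2$ and smooth in $\Omega$, with $|\nabla^2X^W|\le C/d$. Near any $x\in\Omega$, it is a convex combination of values $X^\partial(y)$ with $|y-x|\le Cd(x)$. In particular $|X^W-X_0|\le c_0/2$ in a neighbourhood of $\partial\Omega$ in $\overline\Omega$. Take a smooth cutoff $0\le\zeta\le1$, equal to $1$ near $\partial\Omega$ and supported close enough to $\partial\Omega$. Then
\[
X=\zeta X^W+(1-\zeta)X_0
\]
satisfies $|X-X_0|\le c_0/2$ on $\overline\Omega$.

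Let $x\in\Omega\setminus S_{K_1}(F)$ with $K_1$ large. Then $d(x)$ is small, so $\zeta=1$ near $x$. The points $y\in\partial\Omega$ with $|y-x|\le Cd(x)$ lie on one arc of length at most $C'd(x)$, and this arc avoids $F$. Hence $X$ is constant near $x$.

Finally, set $Y(x)=x+K_0X(x)$ with $K_0=4c_0^{-1}\max_{\overline\Omega}|x|$. On $\overline\Omega$ we have $|Y-K_0X_0|\le\frac34K_0c_0$. So $Y$ satisfies \eqref{inward} with $c=K_0c_0/4$.
\end{proof}

\subsection{Application}

For $f\in H_\lambda$, the function $u(t)=\cos(t\sqrt A)f$ solves $\partial_t^2u+Au=0$. We apply to this equation the multiplier method of Rellich and Morawetz, in the form used for observability in \cite{Lio}.

\begin{proposition}\label{prop:wave}
Let $F$ be admissible. There are $K$, $T_0$, $C$ and $\eta\in(0,1)$ such that, for $\kappa\ge1$, $\lambda\le\kappa^2$ and $f\in H_\lambda$, the vorticity $w(t)=\curl\cos(t\sqrt A)f$ satisfies
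\[
\|\nabla f\|\le C\sup\big\{|w(t,x)|:\ 0\le t\le T_0,\ x\in S_K(F),\ d(x)\ge\eta/\kappa\big\}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:wave}]
We may assume that $\|\nabla f\|=1$. Then $\|\partial_tu\|^2+\|\nabla u\|^2=1$ at all times. Take $Y$ and $K_1$ from Lemma~\ref{lem:field}. We increase $K_1$ so that $S=S_{K_1}(F)$ contains the supports of the $\nabla\chi_i$.

\medskip\noindent\underline{Step 1}: the multiplier $\mathcal Mu$.
Outside $S$ we have $\dv Y=2$ and $\sigma=0$. Hence \eqref{rellich} and \eqref{hardy} give
\[
\|w\|^2\le(Au,\mathcal Mu)+C\|w\|_{L^2(S)} .
\]
We write $(Au,\mathcal Mu)=-\frac{d}{dt}(\partial_tu,\mathcal Mu)+(\partial_tu,\mathcal M\partial_tu)$. The quantity $(\partial_tu,\mathcal Mu)$ is bounded. By \eqref{kinetic}, the last term is at most $C\|\partial_tu\|_{L^2(S)}^2$. On the other hand, for $f=\sum a_je_j$,
\[
\int_0^{T_0}\|w\|^2dt=\sum_j\lambda_ja_j^2\int_0^{T_0}\cos^2(t\sqrt{\lambda_j})\,dt\ge\frac{T_0}2-C.
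\]
Thus, with $C$ independent of $T_0$,
\begin{equation}\label{step1}
T_0\le C+C\int_0^{T_0}\Big(\|\partial_tu\|_{L^2(S)}^2+\|w\|_{L^2(S)}\Big)dt .
\end{equation}

\medskip\noindent\underline{Step 2}: the kinetic energy.
Let $d^*$ and $d_F^*$ be regularized distances to $\partial\Omega$ and to $F$ \cite[Chapter VI, \S2]{Ste}, and let $q=\ln(d_F^*/d^*)$. Since $\dist(\cdot,F)\ge d$, we have $|\nabla q|\le C/d$ and $|\nabla^2q|\le C/d^2$ in $\Omega$. Also, $q$ is bounded above on $S$ by some $q_0$. Fix a smooth function $0\le\beta\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $N\ge1$, set $b=\beta((q-q_0)/N)$. Then $b=1$ on $S$, $b=0$ outside $S'=S_K(F)$ for some $K=K(N)\ge K_1$, and
\[
|\nabla b|\le\frac C{Nd},\qquad|\nabla^2b|\le\frac C{d^2}.
\]
In this step $C$ does not depend on $N$ or $T_0$. For $v=\nabla^\perp\psi\in V$, define
\[
\mathcal Lv=\nabla^\perp\big(b^2\psi^0+\psi-\psi^0\big)=b^2v+2b\,\psi^0\,\nabla^\perp b .
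\]
The second equality holds because $b=1$ on the support of $\nabla(\psi-\psi^0)$. By \eqref{hardy}, $\mathcal Lv$ belongs to $V$ and
\[
\|\mathcal Lv-b^2v\|\le\frac CN\|v\|,\qquad\|\nabla\mathcal Lv\|\le C\|\nabla v\|.
\]
Moreover $\mathcal Lv=0$ outside $S'$. The equation for $u$ gives
\[
(\partial_tu,\mathcal L\partial_tu)=\frac d{dt}(\partial_tu,\mathcal Lu)+(w,\curl\mathcal Lu).
\]
The left-hand side is at least $\|\partial_tu\|_{L^2(S)}^2-C/N$. Integrating in time, we get
\begin{equation}\label{step2}
\int_0^{T_0}\|\partial_tu\|_{L^2(S)}^2dt\le C+\frac{CT_0}N+C\int_0^{T_0}\|w\|_{L^2(S')}dt .
\end{equation}

\medskip\noindent\underline{Step 3}: the boundary layer.
We insert \eqref{step2} in \eqref{step1}. Choosing $N$ and $T_0$ large, we obtain
\[
1\le C\sup_{0\le t\le T_0}\|w(t)\|_{L^2(S')} .
\]
Since $u(t)\in H_\lambda$, we have $\|Au\|\le\kappa\|\nabla u\|\le\kappa$. By \eqref{layer}, the norm of $w(t)$ in $L^2(\Omega\cap\{d<\eta/\kappa\})$ is at most $C\sqrt\eta$. For $\eta$ small this part is absorbed by the left-hand side, and the result follows.
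\end{proof}

\section{Spectral inequality and null controllability}\label{sec:main}

We identify $\R^2$ with $\mathbb C$, so that $\Delta=4\partial\bar\partial$, and we denote the unit disc by $\D$.

\subsection{Carleman inequality}

Bukhgeim's inequality \cite{Buk} is a weighted $L^2$ estimate which rests on this factorization of $\Delta$. We need a version in the uniform norm for high powers of $\partial$ and $\bar\partial$. The factorial in its constant is what produces the exponent $\sqrt\lambda$.

\begin{lemma}\label{lem:carleman}
Let $\varphi$ be continuous on $\overline\D$ and harmonic in $\D$. Set $[U]=\sup_{\overline\D}e^{-\varphi}|U|$ and $[U]_\partial=\sup_{\partial\D}e^{-\varphi}|U|$. For $n\ge1$ and every smooth $U$ on $\overline\D$ with values in a Hermitian space,
\begin{equation}\label{carleman}
[U]\le e^2\max_{0\le j<n}[\bar\partial^jU]_\partial+\frac{2^{n+1}}{(n-1)!}\,[\bar\partial^nU].
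\end{equation}
The same inequality holds with $\partial$ in place of $\bar\partial$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:carleman}]
Let $g$ be holomorphic in $\D$ with real part $\varphi$. Fix $z\in\D$ and set
\[
G(\zeta)=\sum_{j<n}\frac{(\bar z-\bar\zeta)^j}{j!}\,\bar\partial^jU(\zeta).
\]
Then $G(z)=U(z)$, and the sum telescopes under $\bar\partial$:
\[
\bar\partial(e^{-g}G)=e^{-g}\,\frac{(\bar z-\bar\zeta)^{n-1}}{(n-1)!}\,\bar\partial^nU .
\]
The right-hand side is bounded by $\mu=2^{n-1}[\bar\partial^nU]/(n-1)!$. Its Cauchy transform $G_1$ over $\D$ is bounded by $2\mu$, and $e^{-g}G-G_1$ is holomorphic. By the maximum principle, $e^{-\varphi(z)}|U(z)|\le[G]_\partial+4\mu$. This gives \eqref{carleman}. The last statement follows by conjugation.
\end{proof}

As a consequence, $\ln|Z|$ satisfies the mean value inequality of subharmonic functions up to an error which is almost linear in $\kappa$.

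\begin{proposition}\label{prop:mean}
Let $Z\in\mathcal Z_\kappa$ and $B(x,2r)\subset\Omega$. Assume that $|Z|\le e^\varphi$ on $B(x,2r)$, where $\varphi$ is Lipschitz with constant $L/r$. Then, with an absolute constant $C$,
\[
\ln|Z(x)|\le\frac1{2\pi r}\int_{\partial B(x,r)}\varphi+C(1+\kappa r)\ln(2+\kappa r+L).
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
We rescale so that $B(x,r)=\D$. The norm of $\Lambda$ is then at most $k^2$, where $k=\kappa r$. Let $n=\lceil12(1+k)\rceil$ and $R=2+L+k+2n$. We apply the gradient estimate in \eqref{local} $j$ times, with radius $1/R$. For $j\le2n$ and $z\in\partial\D$, each derivative of $Z$ of order $j$ at $z$ is bounded by
\[
(CR)^j\sup_{B(z,j/R)}|Z|\le(CeR)^je^{\varphi(z)}\le R_1e^{\varphi(z)},\qquad R_1=(CeR)^{2n}.
\]

We now use Lemma~\ref{lem:carleman} with the harmonic extension of $\varphi|_{\partial\D}$ as the weight. We apply it first to $Z$ with $\bar\partial$, then to $\bar\partial^nZ$ with $\partial$. Since $\partial^n\bar\partial^nZ=4^{-n}\Lambda^nZ$ and $2^{n+1}/(n-1)!\le8$, we get
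\[
[Z]\le9e^2R_1+4\Big(\frac{k^n}{(n-1)!}\Big)^2[Z].
\]
By the choice of $n$, we have $k^n/(n-1)!\le n(ek/n)^n\le1/4$. Hence $[Z]\le12e^2R_1$. It remains to evaluate at the centre, where the weight is the mean value of $\varphi$ on $\partial\D$.
\end{proof}

\subsection{The stationary case}

Our main estimate is the following.

\begin{theorem}\label{th:spectral}
Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain and let $\omega\subset\Omega$ have positive measure. There is $C=C(\Omega,\omega)$ such that, for all $\lambda\ge2$ and $f\in H_\lambda$,
\begin{equation}\label{spectral}
\|f\|_{H^1(\Omega)}\le\exp\big(C\sqrt\lambda\,\ln^3\lambda\big)\,\|f\|_{L^2(\omega)} .
\end{equation}
\end{theorem}

\begin{remark}
The power $1/2$ of $\lambda$ cannot be lowered. In the unit disc, let $k$ be the first positive zero of the Bessel function $J_{n+1}$, so that $k\sim n$. The stream function $(J_n(kr)-J_n(k)r^n)\cos n\theta$ gives an eigenfunction with eigenvalue $k^2$. After normalization, it is of size $O(e^{-cn})$ near the origin.
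\end{remark}

\begin{remark}
For smooth domains, \eqref{spectral} holds without the logarithm \cite{CL,CSZ}. The point of Theorem~\ref{th:spectral} is that no regularity beyond Lipschitz, no bound on the Lipschitz constant and no star-shapedness is assumed.
\end{remark}

The proof relies on an intermediate result, which carries smallness from an interior disc to a sawtooth region. From now on, $\ell=\ln\kappa$.

\begin{lemma}\label{lem:prop}
There is an admissible set $F$ with the following property. Let $K\ge1$, $\eta\in(0,1)$, and let $D_0$ be a disc with $\overline{D_0}\subset\Omega$. There are $C_*$ and $\kappa_0$ such that, if $\kappa\ge\kappa_0$ and $Z\in\mathcal Z_\kappa$ satisfies
\[
\|Z\|\le1,\qquad\sup_{D_0}|Z|\le\exp(-C_*\kappa\ell^2),
\]
then $|Z|\le1/\kappa$ on $S_K(F)\cap\{d\ge\eta/\kappa\}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:prop}]
We write $\delta(\zeta)=1-|\zeta|$ for $\zeta\in\D$. We shall use Koebe's theorems \cite[Section 1.3]{Pom} in the following form. Let $\Theta$ be conformal on $\D$. Then $|\Theta'(\zeta)|\ge|\Theta'(0)|\delta(\zeta)/8$. On $B(\zeta,\delta(\zeta)/2)$, $|\Theta'|$ is comparable to $|\Theta'(\zeta)|$ with absolute constants. For $\rho\le\delta(\zeta)$, the image of $B(\zeta,\rho)$ contains $B(\Theta(\zeta),\rho|\Theta'(\zeta)|/4)$.

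\medskip\noindent\underline{Step 1}: choice of $F$.
Fix one of the arcs $\Gamma_k$. In a graph chart, choose a Jordan domain $\Omega_k\subset\Omega$ with rectifiable boundary, such that $\partial\Omega_k$ contains a nontrivial closed subarc $\Gamma_k'$ of $\Gamma_k$. Let $\Theta:\D\to\Omega_k$ be conformal. It extends to a homeomorphism of the closures.

By the theorem of F.~and M.~Riesz \cite[Theorem 6.8]{Pom}, $\Theta'$ belongs to the Hardy space $H^1$, and the length of the image of a measurable subset of $\partial\D$ is the integral of $|\Theta'|$ over that subset. In particular, the radial limits of $\Theta'$ are almost everywhere finite and nonzero. Also $|\Theta'|\le P$ in $\D$, where $P$ is the Poisson integral of the boundary values of $|\Theta'|$. By Fatou's theorem, $P$ has finite radial limits almost everywhere.

Hence, for $M$ large, the closed set $I$ of angles $\theta$ such that $\Theta(e^{i\theta})\in\Gamma_k'$ and
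\begin{equation}\label{good}
M^{-1}\le|\Theta'(\rho e^{i\theta})|\le P(\rho e^{i\theta})\le M\qquad\text{for all }0\le\rho<1
\end{equation}
has positive measure. We let $F$ be the union over $k$ of the compact sets $\{\Theta(e^{i\theta}):\theta\in I\}$. It is admissible. In the remaining steps we work with one $k$ at a time, and $\kappa$ is large.

\medskip\noindent\underline{Step 2}: choice of the weight.
Let $\tau=\kappa^{-2}$. We take
\[
\Psi=\Psi_1+s\Psi_0,\qquad\Psi_0(\zeta)=\min\big(1,\log_2(1/|\zeta|)\big),
\]
where $0<s\le\kappa^2$ and $\Psi_1$ solves
\[
\left\{\begin{array}{rcll}
\Delta\Psi_1&=&C_1\ell\,\big(\delta^{-2}+\kappa P\delta^{-1}\big)\mathbf 1_{\{\delta\ge\tau\}},&\text{in }\D,\\
\Psi_1&=&0,&\text{on }\partial\D.
\end{array}\right.
\]
The absolute constant $C_1$ will be fixed in Step 3. We have $\Psi_1\le0$. Since $P\le C/\delta$, we also have $|\Delta\Psi_1|\le\kappa^6$, and so $|\nabla\Psi|\le\kappa^7$.

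For $\theta\in I$ and $2\tau\le t\le1/4$, set $\zeta_t=(1-t)e^{i\theta}$. We claim that
\begin{equation}\label{psi}
\Psi\ge st-C_2\ell^2(1+\kappa t)\qquad\text{on }B(\zeta_t,t/8),
\end{equation}
with $C_2$ depending only on $C_1$ and $M$. On this disc $\Psi_0\ge t$, so we only need to estimate $\Psi_1$.

Let $\mathcal G\ge0$ be the Green function of $\D$. For $r,\rho\in(0,1)$, let $\nu=\max(r,\rho)$. For every harmonic function $U$ in $\D$,
\begin{equation}\label{green}
\int_0^{2\pi}\mathcal G(re^{i\theta'},\rho e^{i\alpha})\,U(\rho e^{i\alpha})\,d\alpha=\frac12\int_{r\rho^2}^{r\rho^2/\nu^2}U(ye^{i\theta'})\,\frac{dy}y .
\end{equation}
It suffices to check this for $U=z^n$ and $U=\bar z^n$, using the expansion
\[
2\pi\mathcal G(re^{i\theta'},\rho e^{i\alpha})=\ln\frac1\nu+\sum_{n\ge1}\frac{(r\rho/\nu^2)^n-(r\rho)^n}{n}\cos n(\theta'-\alpha).
\]
Let $\zeta=re^{i\theta'}\in B(\zeta_t,t/8)$. By \eqref{good} and Harnack's inequality, $P\le2M$ on the segment $[0,\zeta]$. Note that $r\rho^2/\nu^2\le r$. So, for $U=1$ and for $U=P$, the quantity \eqref{green} is at most $2M\ln(1/\nu)\le CM\min(t,1-\rho)$. Integrating in $\rho$, we find
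\[
-\Psi_1(\zeta)\le CC_1M\ell\int_\tau^1\min(t,y)\Big(\frac1{y^2}+\frac\kappa y\Big)dy\le C_2\ell^2(1+\kappa t).
\]
This proves \eqref{psi}.

\medskip\noindent\underline{Step 3}: a maximum principle.
By \eqref{local}, $|Z|\le C(\kappa+1/d)$ in $\Omega$. Hence
\begin{equation}\label{apriori}
|Z|\le\kappa^5\qquad\text{on }\Omega\cap\{d\ge\kappa^{-9/2}\}.
\end{equation}
Koebe's theorems give $d(\Theta(\zeta))\ge c\,\delta(\zeta)^2$, so \eqref{apriori} applies on $\Theta(\{\delta\ge\tau\})$. Assume for the moment that
\begin{equation}\label{small}
|Z\circ\Theta|\le e^{-s}\qquad\text{on }\{|\zeta|\le3/4\}.
\end{equation}
We claim that
\begin{equation}\label{max}
\ln|Z\circ\Theta|+\Psi\le6\ell\qquad\text{on }\{\delta\ge\tau\}.
\end{equation}
We may assume that $Z\circ\Theta$ does not vanish identically on this set. Let $\mu$ be the maximum of the left-hand side, attained at $\zeta_0$, and let $\delta_0=\delta(\zeta_0)$. If $\delta_0\ge1/4$, then $\mu\le0$ by \eqref{small}. If $\delta_0\le2\tau$, then $\mu\le5\ell+4s\tau\le6\ell$.

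It remains to exclude the case $2\tau<\delta_0<1/4$. On the disc $B(\zeta_0,\delta_0/2)$ we have $\delta>\tau$, and $\Psi_0$ is harmonic. The image of this disc contains $B(x_0,2r)$, where
\[
x_0=\Theta(\zeta_0),\qquad r=\delta_0|\Theta'(\zeta_0)|/16.
\]
Set $\varphi=\mu-\Psi\circ\Theta^{-1}$ on $B(x_0,2r)$. Then $|Z|\le e^\varphi$, with equality at $x_0$, and $r|\nabla\varphi|\le C\kappa^7$. Since $P\ge|\Theta'|$, we have, with an absolute $c>0$,
\[
-\Delta\varphi=\frac{\Delta\Psi_1}{|\Theta'|^2}\circ\Theta^{-1}\ge cC_1\ell\,\frac{1+\kappa r}{r^2}.
\]
Thus the mean value of $\varphi$ on $\partial B(x_0,r)$ is at most $\varphi(x_0)-\frac c4C_1\ell(1+\kappa r)$. By Proposition~\ref{prop:mean}, it is at least $\varphi(x_0)-C\ell(1+\kappa r)$, where $C$ is absolute once $\kappa$ is large. This is a contradiction if $C_1$ is large enough, and \eqref{max} is proved.

\medskip\noindent\underline{Step 4}: choice of $s$ and conclusion.
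Let $\theta\in I$ and $\eta/\kappa\le t\le1/4$. By \eqref{psi} and \eqref{max},
\[
\ln|Z\circ\Theta|\le-st+C_3\eta^{-1}\kappa\ell^2t\qquad\text{on }B(\zeta_t,t/8),
\]
with $C_3=2C_2+6$. We choose $s=2C_3\eta^{-1}\kappa\ell^2$, which is at most $\kappa^2$ for $\kappa$ large. By \eqref{apriori} and \eqref{chain} with $t=1$, assumption \eqref{small} holds if $C_*$ is large enough. Setting $x_t=\Theta(\zeta_t)$ and using \eqref{good}, we obtain
\begin{equation}\label{axis}
|Z|\le e^{-st/2}\ \text{ on }B\Big(x_t,\frac t{32M}\Big),\qquad d(x_t)\ge\frac t{4M},\qquad|x_t-\Theta(e^{i\theta})|\le Mt .
\end{equation}

Now let $x\in S_K(F)$ with $d(x)\ge\eta/\kappa$, and let $t=\min(d(x),1/4)$. There are $k$ and $\theta\in I$ such that $|x-\Theta(e^{i\theta})|\le Kd(x)\le Ct$. By \eqref{apriori} and \eqref{axis}, we may apply \eqref{chain} to $x$ and $x'=x_t$. This gives
\[
\ln|Z(x)|\le C(\ell+\kappa t)-\gamma st/2 .
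\]
We have $st\ge2C_3\ell^2$ and $st\ge2C_3\ell^2\kappa t$. So the right-hand side is less than $-\ell$ for $\kappa$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectral}]
Take $F$ from Lemma~\ref{lem:prop}, then $K$, $T_0$, $\eta$ from Proposition~\ref{prop:wave}, then $D_0$ from Lemma~\ref{lem:meas}, and finally $C_*$ from Lemma~\ref{lem:prop}. Let $\kappa=\max(\kappa_1,2\sqrt\lambda)$, where $\kappa_1$ is a large constant. Let $f=\sum a_je_j\in H_\lambda$ with $\|\nabla f\|=1$. By Poincar\'e's inequality, it suffices to show that
\begin{equation}\label{contra}
\|f\|_{L^2(\omega)}\le\exp(-C_4\kappa\ell^3)
\end{equation}
is impossible when $C_4$ is large.

Let $w(t)=\curl\cos(t\sqrt A)f$. We consider the sequence of its Laplacians,
\[
Z_t(x)=\big(\kappa^{-2k}\Delta^kw(t,x)\big)_{k\ge0},
\]
and we denote by $\Sigma$ the shift $(z_k)\mapsto(z_{k+1})$ on square summable sequences. By \eqref{vort}, $Z_t$ takes its values in the span of the sequences $((-\lambda_j/\kappa^2)^k)_{k\ge0}$ with $\lambda_j\le\lambda$. This space is finite dimensional and invariant under $\Sigma$, and $\Delta Z_t=\kappa^2\Sigma Z_t$. Hence $Z_t\in\mathcal Z_\kappa$. Moreover,
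\[
\|\kappa^{-2k}\Delta^kw(t)\|=\big\|\nabla(A/\kappa^2)^k\cos(t\sqrt A)f\big\|\le4^{-k},
\]
so that
\begin{equation}\label{tail}
\|\Sigma^NZ_t\|\le2\cdot4^{-N}\qquad\text{for all }N\ge0 .
\end{equation}

We first show that $Z_0$ is small on $D_0$. Let $N=\lceil(C_*+T_0)\kappa\ell^2\rceil$. By \eqref{tail} and \eqref{local}, the components with $k\ge N$ satisfy
\[
\sup_{D_0}|\Sigma^NZ_0|\le C\kappa\,4^{-N}\le\tfrac12e^{-N}.
\]
For $k<N$ we have $C^{k+1}(2k+1)!\le\exp(C\kappa\ell^3)$. So, by Lemma~\ref{lem:meas}, the first $N$ components of $Z_0$ have norm on $D_0$ at most
\[
\exp(C\kappa\ell^3)\big(C^n\|f\|_{L^2(\omega)}+e^{\kappa-n}\big)\qquad\text{for every }n\ge1.
\]
We take $n=\lceil C_5\kappa\ell^3\rceil$ with $C_5$ large, and then $C_4$ large. Under \eqref{contra}, this norm is at most $\frac12e^{-N}$. Thus $|Z_0|\le e^{-N}$ on $D_0$.

Expanding the cosine gives $Z_t=\sum_k\frac{(\kappa t)^{2k}}{(2k)!}\Sigma^kZ_0$. Hence, for $0\le t\le T_0$,
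\[
\sup_{D_0}|Z_t|\le e^{\kappa T_0-N}\le\exp(-C_*\kappa\ell^2).
\]
By \eqref{tail} with $N=0$, Lemma~\ref{lem:prop} applies to $Z_t/2$. It gives $|w(t)|\le2/\kappa$ on $S_K(F)\cap\{d\ge\eta/\kappa\}$. Proposition~\ref{prop:wave} then yields $1\le C/\kappa$, which is false if $\kappa_1$ is large.
\end{proof}

\subsection{Evolution problem}

\subsubsection{The Stokes system}

The solution of \eqref{stokes} is the function $u\in C([0,T];H)\cap L^2(0,T;V)$ such that $\partial_tu+Au$ is the orthogonal projection of $h\mathbf 1_\omega$ onto $H$, and $u(0)=u_0$.

\begin{theorem}\label{th:control}
Let $\Omega$ and $\omega$ be as in Theorem~\ref{th:spectral}, and let $\beta>1$. There is $C$ such that, for all $T>0$ and $u_0\in H$, there is $h\in L^2((0,T)\times\omega)^2$ for which the solution of \eqref{stokes} satisfies $u(T)=0$, and
\[
\|h\|_{L^2((0,T)\times\omega)}\le C\exp(CT^{-\beta})\,\|u_0\| .
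\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:control}]
We follow L.~Miller's form \cite{Mil} of the Lebeau--Robbiano argument. We may assume $T\le1$. By duality, it suffices to show that $z(t)=e^{-tA}z_0$ satisfies
\begin{equation}\label{obs}
\|z(T)\|^2\le\exp(CT^{-\beta})\int_0^T\|z(t)\|_{L^2(\omega)}^2dt\qquad\text{for all }z_0\in H.
\end{equation}
Let $a=\beta/(1+\beta)>1/2$. By Theorem~\ref{th:spectral}, $\|f\|\le e^{C\lambda^a}\|f\|_{L^2(\omega)}$ for $f\in H_\lambda$ and $\lambda\ge1$.

Let $0<\tau\le1$ and $t\in(\tau/2,\tau)$. The component of $z(t)$ orthogonal to $H_\lambda$ has norm at most $e^{-\lambda\tau/2}\|z_0\|$. Hence
\[
\|z(\tau)\|\le\|z(t)\|\le e^{C\lambda^a}\big(\|z(t)\|_{L^2(\omega)}+2e^{-\lambda\tau/2}\|z_0\|\big).
\]
Let $R\ge1$ and $\mu(\tau)=(R/\tau)^\beta$. We choose $\lambda$ so that $\lambda^a=\mu(\tau)$. Then $\lambda\tau=R\mu(\tau)$ and $1/\tau\le\mu(\tau)$. Squaring and averaging in $t$, we obtain, with $C_6\ge1$ independent of $R$,
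\[
e^{-C_6\mu(\tau)}\|z(\tau)\|^2-e^{-R\mu(\tau)}\|z_0\|^2\le\int_0^\tau\|z(t)\|_{L^2(\omega)}^2dt .
\]
We fix $R=2^\beta C_6$, so that $R\mu(\tau)=C_6\mu(\tau/2)$. We apply this inequality on each interval $(2^{-j-1}T,2^{-j}T)$, $j\ge0$, and add. The sum telescopes and gives \eqref{obs}.
\end{proof}

\subsubsection{The Navier--Stokes system}

We now add the term $(u\cdot\nabla)u$ to the left-hand side of the first equation of \eqref{stokes}. For $u_0\in H$ and $h\in L^2$, the resulting system has a unique solution in $C([0,T];H)\cap L^2(0,T;V)$, and this solution satisfies the energy identity \cite[Chapter III]{Tem}.

\begin{theorem}\label{th:ns}
Let $\Omega$ and $\omega$ be as in Theorem~\ref{th:spectral}. There is $C$ with the following property. If $0<T\le1$ and $u_0\in H$ satisfies $\|u_0\|\le\exp(-C/T^2)$, there is $h\in L^2((0,T)\times\omega)^2$ for which the solution of the Navier--Stokes system satisfies $u(T)=0$. Moreover, every $u_0\in H$ can be driven to rest in a time at most $C\ln(2+\|u_0\|)$.
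\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:ns}]
We use an iteration in time, of the kind described in \cite{LTT,Mar}. Let $0<\tau\le1$. Let $h$ be the control given by Theorem~\ref{th:control} on $(0,\tau)$, with $\beta=2$. Let $z$ and $u$ be the solutions of the Stokes and Navier--Stokes systems with this control and the datum $u_0$. The energy identity and Ladyzhenskaya's inequality give
\[
\|u\|_{L^4((0,\tau)\times\Omega)}\le C\big(\|u_0\|+\|h\|_{L^2}\big)\le\exp(C\tau^{-2})\|u_0\| .
\]
The difference $u-z$ solves the Stokes system with zero datum and source $-\dv(u\otimes u)$. The norm of this source in $L^2(0,\tau;V')$ is at most $\|u\|_{L^4}^2$. Since $z(\tau)=0$, we get
\[
\|u(\tau)\|\le\exp(C\tau^{-2})\|u_0\|^2 .
\]

We repeat this on consecutive intervals of lengths $\tau_j=\frac T5(\frac45)^j$, whose sum is $T$. Let $y_j$ be the norm of $u$ at the beginning of the $j$-th interval. Then $y_{j+1}\le\exp\big(CT^{-2}(25/16)^j\big)y_j^2$. As $25/16<2$, it follows that
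\[
2^{-j}\ln y_j\le\ln y_0+C_7T^{-2}.
\]
If $\ln y_0\le-(C_7+1)T^{-2}$, then $y_j\le\exp(-2^j)$. The norms of the successive controls are then summable. Their concatenation belongs to $L^2$, and $u(T)=0$ by continuity.

For the last statement, we first take $h=0$. Then $\|u(t)\|\le e^{-\lambda_1t}\|u_0\|$, and we wait until the smallness condition holds with $T=1$.
\end{proof}

\subsection{Conclusion}

The Stokes system is null controllable in every bounded Lipschitz domain of the plane, in any time and from any set of positive measure. The Navier--Stokes system has the same property for small data.

Two questions are not answered here. The first is whether the logarithm can be removed from \eqref{spectral}, which would allow $\beta=1$ in Theorem~\ref{th:control}, as in smooth domains. The second concerns dimension three. Our proof uses the dimension in the Carleman inequality, in the stream function, and in Lemma~\ref{lem:field}, where a set of positive length is enough to cut the boundary into small pieces. On a surface one would need good points along whole curves.

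\appendix
\section{Observation on a set of positive measure}

The following estimate is of the type used in \cite{AE,AEWZ}. We prove it because we need the dependence on the order of the derivatives.

\begin{lemma}\label{lem:meas}
Let $\omega\subset\Omega$ have positive measure. There are a disc $D_0$ with $\overline{D_0}\subset\Omega$ and a constant $C$ such that, for $\kappa\ge1$, $\lambda\le\kappa^2$ and $f\in H_\lambda$ with $\|\nabla f\|=1$, and for all integers $k\ge0$ and $n\ge1$,
\[
\sup_{D_0}|\Delta^k\curl f|\le C^{k+1}(2k+1)!\,\big(C^n\|f\|_{L^2(\omega)}+e^{\kappa-n}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:meas}]
Let $x_*\in\Omega$ be a density point of $\omega$, and write $f=\sum a_je_j$. By \eqref{vort}, the function
\[
G(x,y)=\sum_ja_j\lambda_j^{-1}\cosh(y\sqrt{\lambda_j})\,w_j(x)
\]
is harmonic in $\Omega\times\R$. Its norm in $L^2(\Omega\times(-1,1))$ is at most $Ce^\kappa$. Let $f_1=-\nabla^\perp G(\cdot,0)$. Then $\Delta f_1=\nabla^\perp\curl f=\Delta f$, so $f-f_1$ is harmonic. We apply the interior analytic estimates for harmonic functions to $G$, and then to $f-f_1$. They show that $f$ extends holomorphically to the ball of $\mathbb C^2$ with centre $x_*$ and some radius $R=R(d(x_*))$, where it is bounded by $Ce^\kappa$.

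Let $r<R/4$ be so small that $B=B(x_*,r)\subset\Omega$ and $|\omega\cap B|\ge|B|/2$. Let $\mathcal B$ be the ball of $\mathbb C^2$ with centre $x_*$ and radius $2r$. If $Q_n$ is the Taylor polynomial of $f$ of degree $n$ at $x_*$, then
\[
\sup_{\mathcal B}|f-Q_n|\le Ce^\kappa(2r/R)^n .
\]
By Chebysh\"ev's inequality, $|f|\le Cr^{-1}\|f\|_{L^2(\omega)}$ on a set $E\subset B$ with $|E|\ge|B|/4$. The Remez inequality of Yu.~Brudnyi and M.~Ganzburg \cite{BG} states that a real polynomial $Q$ of degree at most $n$ satisfies
\[
\sup_B|Q|\le(8|B|/|E|)^n\sup_E|Q|.
\]
Bernstein's growth inequality, applied in each variable on a square inscribed in $B$, gives $\sup_{\mathcal B}|Q|\le C^n\sup_B|Q|$ with an absolute $C$. We apply both inequalities to the components of $Q_n$. With an absolute constant $C_8$, we obtain
\[
\sup_{\mathcal B}|f|\le C\,C_8^n\big(r^{-1}\|f\|_{L^2(\omega)}+e^\kappa(2r/R)^n\big).
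\]
We fix $r$ so that, in addition, $2rC_8/R\le1/e$. The lemma follows from Cauchy's inequalities, with $D_0=B(x_*,r/2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} J.~Apraiz and L.~Escauriaza. Null-control and measurable sets. \emph{ESAIM Control Optim. Calc. Var.}, 19:239--254, 2013.

\bibitem{AEWZ} J.~Apraiz, L.~Escauriaza, G.~Wang, and C.~Zhang. Observability inequalities and measurable sets. \emph{J. Eur. Math. Soc.}, 16:2433--2475, 2014.

\bibitem{BEG} M.~Boulakia, A.-C.~Egloffe, and C.~Grandmont. Stability estimates for a Robin coefficient in the two-dimensional Stokes system. \emph{Math. Control Relat. Fields}, 3:21--49, 2013. arXiv:1202.1263.

\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR-Izv.}, 7:345--356, 1973.

\bibitem{Buk} A.~L.~Bukhgeim. Extension of solutions of elliptic equations from discrete sets. \emph{J. Inverse Ill-Posed Probl.}, 1:17--32, 1993.

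\bibitem{BM} N.~Burq and I.~Moyano. Propagation of smallness and control for heat equations. \emph{J. Eur. Math. Soc.}, 25:1349--1377, 2023.

\bibitem{CL} F.~W.~Chaves-Silva and G.~Lebeau. Spectral inequality and optimal cost of controllability for the Stokes system. \emph{ESAIM Control Optim. Calc. Var.}, 22:1137--1162, 2016.

\bibitem{CSZ} F.~W.~Chaves-Silva, D.~A.~Souza, and C.~Zhang. Observability inequalities on measurable sets for the Stokes system and applications. \emph{SIAM J. Control Optim.}, 58:2188--2205, 2020.

\bibitem{CCL} J.~Cheng, M.~Choulli, and J.~Lin. Stable determination of a boundary coefficient in an elliptic equation. \emph{Math. Models Methods Appl. Sci.}, 18:107--123, 2008.

\bibitem{FL} C.~Fabre and G.~Lebeau. Prolongement unique des solutions de l'\'equation de Stokes. \emph{Comm. Partial Differential Equations}, 21:573--596, 1996.

\bibitem{FGIP} E.~Fern\'andez-Cara, S.~Guerrero, O.~Yu.~Imanuvilov, and J.-P.~Puel. Local exact controllability of the Navier--Stokes system. \emph{J. Math. Pures Appl.}, 83:1501--1542, 2004.

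\bibitem{Gri} P.~Grisvard. \emph{Elliptic problems in nonsmooth domains}. Pitman, Boston, 1985.

\bibitem{Ima} O.~Yu.~Imanuvilov. Remarks on exact controllability for the Navier--Stokes equations. \emph{ESAIM Control Optim. Calc. Var.}, 6:39--72, 2001.

\bibitem{JL} D.~Jerison and G.~Lebeau. Nodal sets of sums of eigenfunctions. In \emph{Harmonic analysis and partial differential equations}, pages 223--239. University of Chicago Press, 1999.

\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations}, 20:335--356, 1995.

\bibitem{Lio} J.-L.~Lions. Exact controllability, stabilization and perturbations for distributed systems. \emph{SIAM Rev.}, 30:1--68, 1988.

\bibitem{LTT} Y.~Liu, T.~Takahashi, and M.~Tucsnak. Single input controllability of a simplified fluid-structure interaction model. \emph{ESAIM Control Optim. Calc. Var.}, 19:20--42, 2013.

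\bibitem{Mar} F.~Marbach. Time-iteration methods for controllability. Preprint, arXiv:2602.19272, 2026.

\bibitem{Mil} L.~Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14:1465--1485, 2010.

\bibitem{Pom} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, Berlin, 1992.

\bibitem{Sav} G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.}, 152:176--201, 1998.

\bibitem{Ste} E.~M.~Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\bibitem{Tem} R.~Temam. \emph{Navier--Stokes equations. Theory and numerical analysis}. North-Holland, Amsterdam, 1977.

\end{thebibliography}
\end{document}
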